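\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\sft}{\mathsf{t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{\bf Very fast diffusion with anomalous asymptotics.\\
An entropy formula and extinction without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
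\maketitle

\begin{abstract}
We study the extinction of solutions of $u_t=\Delta(u^m/m)$ in dimension $d\ge3$,
for $m$ in an interval $m_0(d)<m<(d-2)/(d+2)$. The model solutions in this range
are King's self-similar solutions of the second kind. They concentrate at a point,
and neither their profile nor their vanishing rate $(T-t)^\alpha$ is explicit.

We construct an entropy whose dissipation measures the distance between the Hessian
of a solution and that of the King solution tangent to it. The entropy formula is
pointwise and holds on any Riemannian manifold, with a Ricci term. We use it to prove
that every bounded positive local solution in $\RR^d$ that vanishes at time $T$ is a
sum, possibly empty, of King solutions with fixed centres and scales, up to an error
$o((T-t)^\alpha)$. No symmetry, smallness or boundary condition is assumed. It
follows that King's exponent is extremal among all bounded self-similar solutions,
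with rigidity in the case of equality.
\end{abstract}

\section{Introduction}

This paper concerns the way in which positive solutions of the fast diffusion equation
\begin{equation}\label{FDE}
\partial_tu=\Delta(u^m/m),\qquad 0<m<m_c=\frac{d-2}{d},\quad d\ge3,
\end{equation}
vanish at a finite time $T$. For data in $\RR^d$ with the tail of a pseudo-Barenblatt
solution, the question was answered by entropy methods in \cite{BBDGV}, and by Bonforte,
Grillo and V\'azquez \cite{BGV} at the exceptional exponent $(d-4)/(d-2)$. In those
results the tail of the datum fixes both the extinction time and the profile. As
\cite{BGV} points out, data with faster decay, such as compactly supported ones, obey a
different law.

The candidate for that law was found by King \cite{K}, and its existence and uniqueness
were proved by Peletier and Zhang \cite{PZ}; see also \cite[Chapter 7]{V}. It is a radial
solution of finite mass,
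\begin{equation}\label{King0}
U(t,x)=(T-t)^{\alpha}\,\Phi\big(|x|/(T-t)^{\beta}\big),\qquad (1-m)\alpha+2\beta=1 .
\end{equation}
The exponents are \emph{anomalous}: they come from a nonlinear eigenvalue problem and
not from a conservation law. Galaktionov and Peletier \cite{GP} proved convergence to
\eqref{King0} for a class of radial data. At the Sobolev exponent
\[
m_s=\frac{d-2}{d+2}
\]
one has $\beta=0$ and the equation is the Yamabe flow. There del Pino and S\'aez
\cite{DS} removed the symmetry assumption by using conformal invariance. The Dirichlet
problem at $m=m_s$ is studied in \cite{JX}.

For $m<m_s$ one has $\beta>0$, so that \eqref{King0} concentrates at a point as it
vanishes. Conformal invariance is lost, and reflection across planes lying outside the
initial support gives no symmetry at the small scale $(T-t)^\beta$. For non-radial
solutions there are the local estimates of \cite{BV,DGV} and the global ones of
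\cite{BF}. They do not identify a profile, and the upper and lower bounds of \cite{BF}
do not match in time.

We determine the asymptotics at King's scale for \emph{all} bounded solutions, for $m$
in an interval $(m_0,m_s)$ that depends only on the dimension. The result is
\begin{equation}\label{intro.exp}
u(t,x)=\sum_jU_{\lambda_j}(t,x-x_j)+o\big((T-t)^\alpha\big)\qquad\mbox{as }t\nearrow T,
\end{equation}
locally uniformly in $x$, where the $U_\lambda$ are the rescaled copies of
\eqref{King0}. The statement is local, so it covers the Cauchy problem and the
Dirichlet problem in any smooth bounded domain. The proof has two ingredients.

(i) An entropy formula that is exact on the anomalous solutions. At each point, the
value and the gradient of a positive function single out one King solution. We find an
entropy density whose dissipation is a positive quadratic form in the difference of the
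two Hessians.

(ii) A localization of this formula whose error terms are integrable in the rescaled
time. They are integrable because $\beta>0$.

The result has two limitations. The number $m_0$ comes from a continuity argument and
is not computed, so the whole range $0<m<m_s$ is not covered. Also, we do not decide
for which data the sum in \eqref{intro.exp} is non-empty.

Section \ref{s.prel} contains the rescaling and the known results that we use, and
Section \ref{s.stat} the statements. The entropy is constructed in Section
\ref{s.prof}. The entropy formula is proved and localized in Section \ref{s.ent}, and
the asymptotic results are proved in Section \ref{s.proofs}. A phase-plane argument is
left to the Appendix.

Let us indicate where the method comes from. The divergence identity behind
\eqref{bochner} is that of Obata \cite{O} and Gidas and Spruck \cite{GS}. Bidaut-V\'eron
\cite{Bi} used it for semilinear heat equations. In those works the multipliers are
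powers of the solution. Ours also depend on the gradient and are built from the profile.
Building a Lyapunov functional from a family of special solutions is Zelenyak's idea
\cite{Z} in one space dimension, and extracting bounds from a functional without a sign
goes back to Giga and Kohn \cite{GK}. Finally, \cite{BGV} draws attention to the links
between entropies for nonlinear diffusion and Perelman's entropy \cite{P}. The formulas
of \cite{LNVV} are modelled on the explicit Barenblatt solutions. The one proved here
is exact on shrinking self-similar solutions of the second kind.

\subsection*{List of notations}

We put $p=1/m$, $\ve=p-\frac{d+2}{d-2}$, $\tau=T-t$, $a(w)=w^{1-p}/p$, and
\[
\mu=\frac2{p-1},\qquad \theta=\frac2{d-2},\qquad \nu=p-1-\theta,\qquad
q=2p-\theta=p+1+\nu,\qquad \kappa=\mu q-d .
\]
Thus $m<m_s$ means $\ve>0$. At $\ve=0$ one has $\mu=\frac{d-2}2$, $\nu=\theta$,
$q=\frac{2(d+1)}{d-2}$ and $\kappa=1$. Throughout, $\ve$ is at most a small number
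$\ve_0(d)$, and the constants in $O(\ve)$ depend only on $d$.

\section{Preliminaries: rescaling, self-similarity and local estimates}\label{s.prel}

\subsection{Rescaled flow equation}

The change of variables
\begin{equation}\label{resc}
u(t,x)=\big[(p-1)\tau\big]^{\frac1{1-m}}\,w(s,x)^p,\qquad s=\frac1{1-m}\log\frac1\tau,
\end{equation}
turns \eqref{FDE} into
\begin{equation}\label{eq.w}
\partial_sw=a(w)\,(\Delta w+w^p).
\end{equation}
This equation is invariant under translations in $s$ and $x$, and under
$w\mapsto \ell^{\mu}w(s,\ell x)$.

\subsection{King's solutions}

For a radial function $F$ we write $F_\ell(x)=\ell^{-\mu}F(x/\ell)$. Then
$w=F_{\lambda\ee^{-\gamma s}}$ solves \eqref{eq.w} if and only if
\begin{equation}\label{eq.F}
\Delta F+F^p=\frac{\gamma}{a(F)}\,(\mu F+x\cdot\nabla F).
\end{equation}
From now on $\gamma$ is the value for which \eqref{eq.F} has a positive radial solution
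with $F(0)=1$ that decays like $|x|^{2-d}$, and $F$ is that solution \cite{K,PZ}. For
small $\ve>0$ we construct it again in the Appendix, together with the estimates that we
need, and we show that $0<\gamma=O(\ve)$. In the original variables we get the
\emph{King solutions}
\begin{equation}\label{King}
U_\lambda(t,x)=\Big(\frac{p-1}{\lambda^2}\Big)^{\frac1{1-m}}\tau^{\alpha}\,
F\Big(\frac{x}{\lambda\tau^{\beta}}\Big)^p,\qquad
\beta=\frac\gamma{1-m},\quad \alpha=\frac{1-2\beta}{1-m}.
\end{equation}
Note that $\ee^{-\gamma s}=\tau^\beta$.

\subsection{Known results}

We use three standard facts, valid for $0<m<m_c$. Let $p_c=d(1-m)/2>1$.

\smallskip\noindent
(R1) \emph{Regularity} \cite{DGV}. A locally uniformly bounded family of nonnegative
local weak solutions of \eqref{FDE} is locally equicontinuous. By classical parabolic
theory, a locally uniform limit is then a smooth limit on the set where it is positive.

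\smallskip\noindent
(R2) \emph{Local smoothing} \cite[Theorem 2.1]{BV}. Let $r>p_c$ and
$\vartheta=1/(2r-d(1-m))$. Nonnegative local solutions satisfy, for $t>t_1$,
\[
\sup_{B_{R/2}}u(t)\le \frac{C}{(t-t_1)^{d\vartheta}}
\Big(\int_{B_R}u(t_1)^r\rd x\Big)^{2\vartheta}
+C\Big(\frac{t-t_1}{R^2}\Big)^{\frac1{1-m}},\qquad C=C(d,m,r).
\]

\noindent
(R3) \emph{Extinction} \cite{BC,BV,V}. Let $0\le u_0\in L^1\cap L^\infty$, $u_0\not\equiv0$.
The solution of the Cauchy problem, or of the homogeneous Dirichlet problem in a smooth
bounded domain, is bounded by $\|u_0\|_\infty$. It is positive and smooth in the interior
until it vanishes, at a time $T\le C(d,m)\|u_0\|_{p_c}^{1-m}$.

\section{Statement of the main results}\label{s.stat}

Let $\Omega\subset\RR^d$ be open. A \emph{vanishing solution} in $\Omega$ is a bounded,
positive, smooth solution of \eqref{FDE} in $(0,T)\times\Omega$ such that $u(t)\to0$ in
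$L^1_{\rm loc}(\Omega)$ as $t\nearrow T$. The solutions in (R3) are examples.

For every $d\ge3$ there is $m_0=m_0(d)<m_s$ such that all the statements of this section
hold for $m_0<m<m_s$.

\begin{thm}[Asymptotics at the extinction time]\label{thm.main}
Let $u$ be a vanishing solution in $\Omega$. There are an at most countable, possibly
empty, set $\Sigma=\{x_j\}\subset\Omega$ and numbers $\lambda_j>0$ such that, for every
compact $\cK\subset\Omega$, we have $\sum_{x_j\in\cK}\lambda_j^{-\kappa}<\infty$ and
\begin{equation}\label{expansion}
\lim_{t\nearrow T}\ (T-t)^{-\alpha}\sup_{x\in\cK}
\Big|u(t,x)-\sum_{x_j\in\cK}U_{\lambda_j}(t,x-x_j)\Big|=0 .
\end{equation}
Moreover, if $B_{2R}(x)\subset\Omega$, then
\begin{equation}\label{rate}
u(t,x)\le C\,(T-t)^\alpha\qquad\forall\,t\in(0,T),
\end{equation}
where $C$ depends only on $d$, $m$, $R$, $T$ and $\sup u$.
\end{thm}

We shall see that for each $(w,\xi)\in(0,\infty)\times\RR^d$ there is exactly one pair
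$(\ell,y)$ with $F_\ell(y)=w$ and $\nabla F_\ell(y)=\xi$. We put
$H(w,\xi)=D^2F_\ell(y)$ and call
\[
M=D^2w-H(w,\nabla w)
\]
the \emph{defect} of a positive function $w$. Formula \eqref{yH} for $H$ makes sense on
any Riemannian manifold.

\begin{thm}[Entropy formula]\label{thm.entropy}
There are smooth functions $L(w,\xi)$ and $J(w,\xi)>0$, and a quadratic form
$Q=Q_{w,\xi}$ on symmetric matrices, with the following property. Every positive smooth
solution of \eqref{eq.w} on a Riemannian manifold of dimension $d$ satisfies
\begin{equation}\label{identity}
\partial_sL-\gamma\kappa L=\dive{\bf Y}-Q(M)-J\Ric(\nabla w,\nabla w),
\end{equation}
where all functions are evaluated at $(w,\nabla w)$ and ${\bf Y}$ is the vector field
\eqref{defY}. There are positive constants $c,C$, depending only on $d$, such that
\begin{equation}\label{bounds}
c\,w^{-\theta}|M|^2\le Q(M)\le C\,w^{-\theta}|M|^2,\qquad
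|{\bf Y}|\le C\,w^{-\theta}|\nabla w|\,\big(|M|+w^p\big).
\end{equation}
In $\RR^d$, the only positive solutions with $M\equiv0$ are the translates of the King
solutions.
\end{thm}

In particular, $\ee^{-\gamma\kappa s}\int L$ is nonincreasing on a closed manifold with
$\Ric\ge0$. Our first corollary characterizes King's solution with no assumption of
symmetry or decay.

\begin{cor}[Extremality and rigidity]\label{cor.ss}
Let $u=\tau^{\alpha'}\Psi(x/\tau^{\beta'})$ solve \eqref{FDE} in $\RR^d$, where
$(1-m)\alpha'+2\beta'=1$, $\alpha'>0$, and $\Psi$ is positive, smooth and bounded. Then
$\alpha'\ge\alpha$, with equality only if $u=U_\lambda$ for some $\lambda>0$.
\end{cor}

The second one applies to solutions that need not vanish.

\begin{cor}[Optimal local $L^1$--$L^\infty$ estimate]\label{cor.L1}
Let $0<u\le1$ be a smooth solution of \eqref{FDE} in $(-1,0]\times B_1$. Then
\[
\sup_{B_{1/2}}u(0)\le C(d,m)\Big(\int_{B_1}u(0,x)\rd x\Big)^{\frac{\alpha}{\alpha+d\beta}},
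\]
and the exponent cannot be replaced by a larger one.
\end{cor}

\section{Analysis of the profile and construction of the entropy}\label{s.prof}

\subsection{Scale-invariant quantities}

Let $r=|x|$ and let a dot stand for $r\,{\rm d}/{\rm d}r$. We introduce
\[
f=-\frac{rF'}{F},\qquad z=\frac{(F')^2}{F^{p+1}},\qquad h=-\frac{F'}{rF^p}=\frac zf,\qquad
S=1-\gamma p(\mu-f).
\]
Equation \eqref{eq.F} reads $\Delta F=-SF^p$, that is, $F''=F^p((d-1)h-S)$. It follows that
\begin{equation}\label{defN}
\frac{\dot z}{z}=\frac Nh,\qquad\mbox{where}\quad N=2S-2(d-1)h+(p+1)z .
\end{equation}
We also need
\[
\rho(r)=\exp\Big(-\gamma\int_0^r\frac{\bar r\rd\bar r}{a(F(\bar r))}\Big),\qquad
\Gamma=\frac{2\theta}{d}\,\frac{\rho\,F^{-\nu}}{h}.
\]
We call a function of $z\in[0,\infty)$, depending on $\ve$, \emph{regular} if it is a smooth
function of $\big(z/(1+z),\ve\big)\in[0,1]\times[0,\ve_0]$. If $\varphi$ is regular, so is
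$(1+z)^2\varphi'$. If moreover $\varphi$ equals a constant $\varphi_0$ at $\ve=0$, then
$|\varphi-\varphi_0|+(1+z)|\varphi'|=O(\ve)$ uniformly in $z$.

\begin{lem}\label{lem.profile}
For small $\ve>0$ we have $0<\gamma=O(\ve)$. The profile $F$ is decreasing, and $r\mapsto z$
is an increasing bijection of $[0,\infty)$. As functions of $z$, the quantities $f$, $S$,
$h/(1+z)$, $N/h$ and $\Gamma$ are regular, and $S=dh$ at $z=0$. At $\ve=0$,
\[
\gamma=0,\qquad S=1,\qquad h=\frac1d+\frac z{d-2},\qquad N=2h,\qquad \Gamma=2\theta=p-1 .
\]
\end{lem}

The proof is in the Appendix.

\subsection{The tangent profile}

Given $(w,\xi)\in(0,\infty)\times\RR^d$, put $z=|\xi|^2/w^{p+1}$. This quantity is
invariant under scaling. Hence the equations $F_\ell(y)=w$, $\nabla F_\ell(y)=\xi$ have
exactly one solution: $z$ determines $|y|/\ell$, then $w$ determines $\ell$, and $\xi$ gives
the direction of $y$. Explicitly,
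\begin{equation}\label{yH}
y=-\frac{\xi}{w^ph(z)},\qquad
H(w,\xi)=-w^ph(z)\,I+\frac{dh(z)-S(z)}{z}\,\frac{\xi\otimes\xi}{w}.
\end{equation}
Both are smooth in $(w,\xi)$, because $dh-S$ vanishes at $z=0$. Also $\tr H=-Sw^p$.
Therefore \eqref{eq.w} can be written as
\begin{equation}\label{eq.wM}
\partial_sw=a\tr M+V,\qquad V=\gamma w(\mu-f)=\gamma(\mu w+y\cdot\nabla w).
\end{equation}

\begin{lem}\label{lem.rigid}
Let $w\ge0$, $w\not\equiv0$, be continuous on $(s_1,s_2)\times\RR^d$. Assume that on
$\{w>0\}$ it is a smooth solution of \eqref{eq.w} with $M=0$. Then
$w(s,x)=F_{\lambda\ee^{-\gamma s}}(x-x_0)$ for some $\lambda>0$ and $x_0\in\RR^d$.
\end{lem}

\begin{proof}
Let $w(s,\bar x)>0$, and choose $\ell,x_0$ so that $F_\ell(\cdot-x_0)$ has the same value
and gradient as $w(s)$ at $\bar x$. Along each ray from $\bar x$, the pairs (value,
gradient) of the two functions solve the same smooth system of ODEs. So they agree as long
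as $w$ stays positive. Since $F_\ell>0$ and $w$ is continuous, they agree on the whole ray.

Thus $w(s)=F_{\ell(s)}(\cdot-x_0(s))$ on the open set of times where $w(s)\not\equiv0$, with
smooth parameters. By \eqref{eq.wM},
\[
(\ell'/\ell+\gamma)\,(\mu F_\ell+x\cdot\nabla F_\ell)+x_0'\cdot\nabla F_\ell=0\quad\mbox{in }\RR^d .
\]
Hence $\ell'=-\gamma\ell$ and $x_0'=0$. By continuity, that set of times is also closed.
\end{proof}

\subsection{The entropy density}

We look for $L$ in the homogeneous form
\begin{equation}\label{defL}
L(w,\xi)=w^q\,l(z),\qquad\mbox{so that}\quad L_\xi=2w^\nu l'(z)\,\xi .
\end{equation}
Let $E=L_w-\dive L_\xi$ be its Euler--Lagrange expression. By \eqref{defN} we have
$\nabla z\cdot\nabla F=-F^pzN$, so the value of $E$ on the profile is
\begin{equation}\label{E0}
E_0=F^{q-1}\big[2zN\,l''+\big(2S-(p+1+2\nu)z\big)\,l'+q\,l\big].
\end{equation}
We want $E_0$ to be the adjoint of the scaling mode $Z=\mu F+rF'=F(\mu-f)$. Precisely, we
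require
\begin{equation}\label{adjoint}
a(F)\,E_0=c_1\,\rho\,Z,\qquad c_1=\frac{2\theta}{pd}.
\end{equation}
By \eqref{E0} and the definition of $\Gamma$, this is the linear ODE
\begin{equation}\label{ode}
2zN\,l''+\big(2S-(p+1+2\nu)z\big)\,l'+q\,l=\psi,\qquad \psi=\Gamma\,(\mu h-z).
\end{equation}

\begin{lem}\label{lem.l}
Equation \eqref{ode} has a solution $l\in C^\infty[0,\infty)$ such that, uniformly in $z$,
\[
|l'-1|+z|l''|=O(\ve),\qquad l(0)=-\frac{(d-1)(d-2)}{d(d+1)}+O(\ve).
\]
\end{lem}

\begin{proof}
The derivative of \eqref{ode}, written for $\varphi=l'-1$, is
\begin{equation}\label{ode2}
2zN\varphi''+B\varphi'-(\nu-2S')\varphi=\psi'+\nu-2S',
\end{equation}
with $B=2(zN)'+2S-(p+1+2\nu)z$. The functions $\psi'$ and $S'$ are regular, and at $\ve=0$
we have $\psi=\frac2d-\theta z$ and $S'=0$. So the right-hand side of \eqref{ode2} is
$O(\ve)$, and $\nu-2S'\ge\theta/2$.

At $z=0$ we have $S=dh$ and $N=2h$, hence $B=(d+2)N$. Put $z=|\eta|^2$ with
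$\eta\in\RR^{d+2}$. The left-hand side of \eqref{ode2} becomes
\[
\tfrac12N\,\Delta_\eta\varphi+\frac{B-(d+2)N}{2z}\,\eta\cdot\nabla_\eta\varphi-(\nu-2S')\varphi .
\]
The coefficients are smooth, $N$ is comparable to $1+|\eta|^2$, and the fraction is bounded,
uniformly in $\ve$. We solve the equation in large balls with zero boundary values. By the
maximum principle the solutions are radial and $O(\ve)$. In the limit we obtain a smooth
radial solution $\varphi=O(\ve)$ in $\RR^{d+2}$, which is a smooth function of $z$. The
interior gradient estimate in balls of radius $(1+|\eta|)/2$ gives $z|\varphi'|=O(\ve)$.

Finally we put $l(z)=l(0)+\int_0^z(1+\varphi)$ and choose $l(0)$ so that \eqref{ode} holds at
$z=0$. This gives $q\,l(0)=\frac2d-2+O(\ve)$, as stated.
\end{proof}

\section{Nonlinear entropy method}\label{s.ent}

\subsection{The entropy formula. Proof of Theorem \ref{thm.entropy}}

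Write $g=|\xi|$ and $r=|y|=g/(w^ph)$, and regard all scalar quantities as functions of
$(w,g)$. Subscripts $w$ and $g$ denote partial derivatives. Define
\begin{equation}\label{defJ}
\Lambda=gL_g-L,\qquad \omega=\frac{w^q\,\Gamma hN}{p(p-1)},\qquad
J=\frac{r^2\,(\omega-\gamma\Lambda)}{(d-1)\,g^2}.
\end{equation}
In terms of $z$,
\begin{equation}\label{Jz}
J=\frac{w^{-\theta}}{d-1}\Big[\frac{\Gamma N}{p(p-1)h}-\gamma\,\frac{2zl'-l}{h^2}\Big],
\end{equation}
so $J$ is smooth in $(w,\xi)$. The flux is
\begin{equation}\label{defY}
{\bf Y}=a\,(\tr M)\,L_\xi+\gamma L\,y-J\big((\tr M)\nabla w-M\nabla w\big).
\end{equation}

\noindent$\bullet$ \textsc{Reduction to a quadratic polynomial.}
By continuity we may assume $g>0$. Let $e=\xi/g$. We decompose a symmetric matrix $P$ into
four parts: $\sfn=Pe\cdot e$, the tangential trace $\sft=\tr P-\sfn$, the vector
$b=Pe-\sfn e$, and the trace-free part $\Pi$ of the restriction of $P$ to $e^\perp$. For
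$P=H$ we have $b=0$, $\Pi=0$ and $\sft=\sft_0=-(d-1)g/r$. We call $\sfn_0$ the corresponding
value of $\sfn$.

By \eqref{eq.wM} we can write ${\bf Y}=\partial_sw\,L_\xi-{\bf A}$, where
\begin{equation}\label{defK}
{\bf A}=K\nabla w+J\big(\Delta w\,\nabla w-D^2w\,\nabla w\big),\qquad
gK=VL_g+\gamma rL-gJ\sft_0 .
\end{equation}
We have $\partial_sL=E\,\partial_sw+\dive(\partial_sw\,L_\xi)$. With $P=D^2w$ we also have
\begin{equation}\label{bochner}
\dive\big(\Delta w\,\nabla w-D^2w\,\nabla w\big)
=2(\sfn\sft-|b|^2)+\tfrac{d-2}{d-1}\,\sft^2-|\Pi|^2-\Ric(\nabla w,\nabla w).
\end{equation}
The vector field in \eqref{bochner} equals $g(\sft e-b)$, and
$\nabla J=gJ_w\,e+J_g(\sfn e+b)$. Put $\tilde J=2J+gJ_g$. We obtain
\[
\partial_sL-\gamma\kappa L-\dive{\bf Y}=\cP(D^2w)-J\Ric(\nabla w,\nabla w),
\]
where
\begin{equation}\label{defP}
\begin{split}
\cP(P)={}&a\,(\sfn+\sft+w^p)\Big(L_w-gL_{gw}-L_{gg}\,\sfn-\frac{L_g}{g}\,\sft\Big)-\gamma\kappa L\\
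&+(gK)_g\,\sfn+K\sft+g^2K_w+g^2J_w\,\sft
+\tilde J\,(\sfn\sft-|b|^2)+J\Big(\frac{d-2}{d-1}\,\sft^2-|\Pi|^2\Big).
\end{split}
\end{equation}
Let $-Q$ be the quadratic part of $\cP$, that is,
\begin{equation}\label{defQ}
Q(P)=a\,(\sfn+\sft)\Big(L_{gg}\,\sfn+\frac{L_g}{g}\,\sft\Big)
-\tilde J\,(\sfn\sft-|b|^2)-J\Big(\frac{d-2}{d-1}\,\sft^2-|\Pi|^2\Big).
\end{equation}
The polynomial $\cP$ has no terms linear in $b$ or $\Pi$. So \eqref{identity}, which says that
$\cP(P)=-Q(P-H)$, follows if $\cP$, $\partial_{\sfn}\cP$ and $\partial_{\sft}\cP$ vanish at
$P=H$. By scaling it is enough to check this when $\ell=1$, that is, for $w=F(r)$ and
$g=-F'(r)$. In the next four steps a prime denotes the total derivative in $r$ along the
profile. Thus $w'=-g$ and $g'=-\sfn_0$.

\medskip
\noindent$\bullet$ \textsc{The value at $H$.}
Take the Euclidean solution $w=F_{\ee^{-\gamma s}}$. Then $M=0$ and $y=x$, so
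${\bf Y}=\gamma Lx$. By the homogeneity of $L$,
\[
\partial_sL=\gamma\,(\mu qL+x\cdot\nabla L)=\gamma\kappa L+\dive{\bf Y}.
\]
Hence $\cP(H)=0$.

\medskip
\noindent$\bullet$ \textsc{A Wronskian.}
On radial functions, the linearization of \eqref{eq.F} has the form
\[
\mathcal{A}\varphi=(r^{d-1}\rho)^{-1}(r^{d-1}\rho\,\varphi')'+c(r)\varphi .
\]
Every $F_\ell$ solves \eqref{eq.F}, so $\mathcal{A}Z=0$. Differentiating \eqref{eq.F} in $r$
gives $\mathcal{A}g=\big(\frac{d-1}{r^2}+\frac\gamma a\big)g$. Therefore $W=Zg'-Z'g$ satisfies
\begin{equation}\label{wr}
(r^{d-1}\rho W)'=r^{d-1}\rho\,Zg\,\Big(\frac{d-1}{r^2}+\frac\gamma a\Big).
\end{equation}
From $Z=\mu F-rg$ we get $W=\mu Fg'+(\mu+1)g^2=F^{p+1}N/(p-1)>0$. Comparing with
\eqref{defJ}, we see that $\omega=c_1\rho W$.

Next we differentiate the relations $w=F_\ell(r)$, $g=-F_\ell'(r)$ at $\ell=1$. We find
${\rm d}w=-g\rd r-Z\rd\ell$ and ${\rm d}g=g'\rd r+Z'\rd\ell$, hence $r_g=Z/W$. Together with
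\eqref{adjoint} and \eqref{wr}, this gives
\begin{equation}\label{omega}
r_g\,\omega=aE_0,\qquad
(r^{d-1}\omega)'=r^{d-1}gE_0\Big(\frac{(d-1)a}{r^2}+\gamma\Big).
\end{equation}

\noindent$\bullet$ \textsc{The derivative in $\sfn$.}
From \eqref{defP},
\[
\partial_{\sfn}\cP(H)=aE_0-VL_{gg}+(gK)_g+\tilde J\sft_0 .
\]
Since $V=\gamma(\mu w-rg)$, we have $(VL_g+\gamma rL)_g=VL_{gg}-\gamma r_g\Lambda$. Since
$gJ\sft_0=-(d-1)g^2J/r$, we have $(gJ\sft_0)_g=\tilde J\sft_0+(d-1)g^2J\,r_g/r^2$. Using
\eqref{defK}, \eqref{defJ} and \eqref{omega},
\[
\partial_{\sfn}\cP(H)=aE_0-r_g\Big(\gamma\Lambda+\frac{(d-1)g^2J}{r^2}\Big)=aE_0-r_g\,\omega=0 .
\]

\noindent$\bullet$ \textsc{The derivative in $\sft$.}
Along the profile, $(g^2J)'=-g^3J_w-g\tilde J\sfn_0$. Hence
\[
\begin{split}
g\,\partial_{\sft}\cP(H)
&=agE_0-VL_g+gK+g^3J_w+g\tilde J\sfn_0+2\,\tfrac{d-2}{d-1}\,gJ\sft_0\\
&=agE_0+\gamma rL-(g^2J)'-(d-3)\frac{g^2J}{r}\\
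&=agE_0+\gamma rL-\frac{r^{3-d}}{d-1}\,\big(r^{d-1}(\omega-\gamma\Lambda)\big)' .
\end{split}
\]
We have $E_0=L_w+r^{1-d}(r^{d-1}L_g)'$ and $\Lambda'=g(L_g)'+gL_w$, so that
\[
(r^{d-1}\Lambda)'=r^{d-1}\Big(gE_0-\frac{d-1}{r}\,L\Big).
\]
Combining this with \eqref{omega} gives
\[
\big(r^{d-1}(\omega-\gamma\Lambda)\big)'=(d-1)\,r^{d-3}\,(agE_0+\gamma rL).
\]
Thus $\partial_{\sft}\cP(H)=0$, and \eqref{identity} is proved.

\medskip
\noindent$\bullet$ \textsc{Positivity.}
By \eqref{defL},
\[
a\,\frac{L_g}{g}=\frac2p\,w^{-\theta}\,l',\qquad aL_{gg}=\frac2p\,w^{-\theta}\,(l'+2zl'').
\]
By Lemma \ref{lem.l}, both equal $\frac2pw^{-\theta}(1+O(\ve))$. By \eqref{Jz} and Lemmas
\ref{lem.profile} and \ref{lem.l},
\[
J=\frac{2\,w^{-\theta}}{p(d-1)}\,\big(1+O(\ve)\big),\qquad gJ_g=2z\,\partial_zJ=w^{-\theta}O(\ve).
\]
Inserting these values in \eqref{defQ} we obtain
\[
Q(M)=\frac{2\,w^{-\theta}}{p(d-1)}\Big[\,|M|^2+(d-2)(\tr M)^2+O(\ve)|M|^2\Big].
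\]
This gives the bounds on $Q$ for small $\ve$. The bound on ${\bf Y}$ follows from
\eqref{defY}, since $|Ly|=w^{p-\theta}g\,|l|/h$ and $l/h$ is bounded. The last assertion of
the theorem is Lemma \ref{lem.rigid}. \qed

\subsection{Localization}

From now on we work in $\RR^d$. Fix $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and
$\zeta=1$ on $B_{1/2}$. Put
\[
\sigma=\frac{\nu+\theta}{\nu+2}\in(0,1],\qquad \chi=\zeta^k,\quad\mbox{with an integer }k\ge2+\frac2\sigma .
\]
For a positive solution of \eqref{eq.w} in $B_2$ we define
\[
\begin{aligned}
\cE&=\ee^{-\gamma\kappa s}\!\int\chi\,L\rd x,&\qquad
\cD&=\ee^{-\gamma\kappa s}\!\int\chi\,w^{-\theta}|M|^2\rd x,\\
\cI&=\ee^{-\gamma\kappa s}\!\int\chi\,\big(w^\nu|\nabla w|^2+w^q\big)\rd x,&\qquad
\cG&=\ee^{-\gamma\kappa s}\!\int\zeta^2|\nabla\log w|^2\rd x .
\end{aligned}
\]
The entropy $\cE$ has no sign, but together with the dissipation it controls $\cI$.

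\begin{lem}\label{lem.loc}
With positive constants that depend only on $d$ and $m$,
\begin{gather}
\Big|\frac{{\rm d}\cE}{{\rm d}s}+\ee^{-\gamma\kappa s}\!\int\chi\,Q(M)\rd x\Big|
\le C\,(\cD+\cI)^{1-\sigma/2}\,\cG^{\sigma/2},\label{loc1}\\
\cI\le C_1\,\cE+C\,(\cD+\cG).\label{loc2}
\end{gather}
Moreover, $L_*=\int_{\RR^d}L(F,\nabla F)\rd x$ is finite and positive.
\end{lem}

\begin{proof}
Let $\cB=\ee^{-\gamma\kappa s}\int\zeta^{k-2}w^{-\theta}|\nabla w|^2\rd x$. We have
$-\theta=(1-\sigma)\nu-2\sigma$ and $k-2\ge(1-\sigma)k+2\sigma$. H\"older's inequality gives
\begin{equation}\label{holder}
\cB\le\cI^{1-\sigma}\cG^\sigma .
\end{equation}
By \eqref{bounds} and $q=2p-\theta$,
\[
\ee^{-\gamma\kappa s}\int|\nabla\chi||{\bf Y}|\rd x\le C\,\cB^{1/2}(\cD+\cI)^{1/2}.
\]
With \eqref{identity} and \eqref{holder}, this proves \eqref{loc1}.

Next we multiply $\tr M=\Delta w+Sw^p$ by $\chi w^{1+\nu}=\chi w^{q/2}w^{-\theta/2}$ and
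integrate by parts. We get
\begin{equation}\label{virial}
\ee^{-\gamma\kappa s}\int\chi\,w^q\big(S-(1+\nu)z\big)\rd x\le C\,\cI^{1/2}(\cD+\cB)^{1/2}.
\end{equation}
On the other hand, Lemmas \ref{lem.profile} and \ref{lem.l} give
\begin{equation}\label{pointwise}
l+\frac{d-2}{d+1}\big(S-(1+\nu)z\big)=\frac{z}{d+1}+\frac{d-2}{d(d+1)}+O(\ve)(1+z)\ge c\,(1+z).
\end{equation}
Therefore $c\,\cI\le\cE+C\,\cI^{1/2}(\cD+\cB)^{1/2}$. Estimate \eqref{loc2} follows from
\eqref{holder} and Young's inequality.

Finally, the decay of $F$ makes $F^q(1+z)$ integrable, and multiplying $\Delta F+SF^p=0$ by
$F^{1+\nu}$ gives $\int F^q(S-(1+\nu)z)\rd x=0$. So $L_*>0$ by \eqref{pointwise}.
\end{proof}

The error term $\cG$ decays exponentially on average. The constant in the next lemma does
not depend on the solution, which will allow us to use it in very small balls.

\begin{lem}\label{lem.G}
Let $u$ be a vanishing solution in $B_2$. Define $w$ by \eqref{resc}, with $T$ replaced by
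any $T'\ge T$. If $w$ is defined on $[s,s']$ and $s'\le s+1$, then
\[
\int_s^{s'}\cG\le C(d,m)\,\ee^{-\gamma\kappa s}.
\]
\end{lem}

\begin{proof}
We first argue as Herrero and Pierre \cite{HP}. Let $\phi$ be a high power of
$\zeta(\cdot/2)$, so that $|\Delta\phi|\le C\phi^m$. Then
$|\frac{\rm d}{{\rm d}t}\int u\phi|\le C(\int u\phi)^m$. Integrating from $t$ to $T$ gives
$\int_{B_1}u(t)\le C(T-t)^{1/(1-m)}$. Hence $\int_{B_1}w^p\le C$, and so
$\int_{B_1}w^{p-1}\le C$. Multiplying $pw^{p-1}\partial_sw=\Delta w+w^p$ by $\zeta^2/w$ we get
\[
\frac p{p-1}\,\frac{\rm d}{{\rm d}s}\int\zeta^2w^{p-1}\rd x\ \ge\
\frac12\int\zeta^2|\nabla\log w|^2\rd x-2\int|\nabla\zeta|^2\rd x .
\]
It remains to integrate over $[s,s']$.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\subsection{A priori bounds}

\begin{prop}\label{prop.bounds}
Let $u\le\bar u$ be a vanishing solution in $B_2$ with $T=1$, and let $s_1$ be the rescaled
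time corresponding to $t=1/2$. There is $C=C(d,m,\bar u)$ such that
\[
\int_{s_1}^\infty\cD\le C,\qquad \sup_{s\ge s_1}\int_s^{s+1}\cI\le C,\qquad
\sup_{B_{1/4}}u(t)\le C(1-t)^\alpha\quad\forall\,t\in(0,1).
\]
\end{prop}

\begin{proof}
$\bullet$ \textsc{The entropy at the two ends.}
Testing \eqref{FDE} with $u^m\zeta(x/2)^2$ gives
$\int_{1/4}^{1/2}\int_{B_1}|\nabla u^m|^2\le C$. Fix $t_0\in(1/4,1/2)$ with
$\int_{B_1}|\nabla u^m(t_0)|^2\le C$.

We first rescale with a later time $T'\in(1,2]$ in place of $T$. The interval $[t_0,1)$
becomes a bounded interval $[s_0,s_2)$, with $|s_0|\le C$ and $\cE(s_0)\le C$. As $s\to s_2$,
the function $w$ stays bounded and tends to zero in $L^1(B_1)$. Since $L\ge-Cw^q$, we get
\begin{equation}\label{end}
\liminf_{s\to s_2}\cE(s)\ge0 .
\end{equation}
All the constants below are independent of $T'$.

\medskip
\noindent$\bullet$ \textsc{Integrating the differential inequality.}
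By \eqref{bounds}, \eqref{loc1} and Young's inequality, for $0<\delta\le1$,
\[
\frac{{\rm d}\cE}{{\rm d}s}\le-c\,\cD+\delta\,(\cD+\cI)+C\delta^{-2/\sigma}\cG .
\]
We take $\delta=\delta_0\,\ee^{-\gamma\kappa\sigma(s-s_0)/4}$ with $\delta_0$ small, and insert
\eqref{loc2}. This yields
\[
\frac{{\rm d}\cE}{{\rm d}s}+\frac c2\,\cD\le C_1\delta\,\cE+C\delta^{-2/\sigma}\cG .
\]
Since $\gamma\kappa>0$, we have $\int_{s_0}^{s_2}\delta\le C$, and Lemma \ref{lem.G} gives
$\int_{s_0}^{s_2}\delta^{-2/\sigma}\cG\le C$. The factor
$\Theta(s)=\exp(-C_1\int_{s_0}^s\delta)$ is thus bounded below, and
\[
\Theta(s)\,\cE(s)+\frac c2\int_{s_0}^s\Theta\,\cD\le C\qquad\forall\,s\in[s_0,s_2).
\]
Hence $\cE\le C$ and, by \eqref{end}, $\int_{s_0}^{s_2}\cD\le C$. Now \eqref{loc2} and Lemma
\ref{lem.G} bound the integral of $\cI$ over unit intervals. As $T'\searrow1$ we have
$s_2\to\infty$, and the rescaled solutions converge smoothly on compact sets. This proves the
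first two estimates.

\medskip
\noindent$\bullet$ \textsc{The pointwise bound.}
We may assume that $s=s(t)\ge s_1+2$. Choose a time in $[s-2,s-1]$ at which $\cI\le C$, and
let $t_1$ be the corresponding original time. Both $t-t_1$ and $1-t_1$ are comparable to
$\tau=1-t$. Since $\frac{2mq}{1-m}=\mu q=\kappa+d$,
\[
\int_{B_{1/2}}u(t_1)^{mq}\rd x\le C\,\tau^{\frac{\kappa+d}{2}-\beta\kappa}.
\]
We apply (R2) with $r=mq$, for which $\vartheta=1/((1-m)\kappa)>0$. The first term of (R2) is
at most a constant times
\[
\tau^{\vartheta(-d+\kappa+d-2\beta\kappa)}=\tau^{\frac{1-2\beta}{1-m}}=\tau^\alpha ,
\]
and the second one is of smaller order.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

If $B_{2R}(\bar x)\subset\Omega$, Proposition \ref{prop.bounds} applies to
\begin{equation}\label{normalize}
(R^2/T)^{\frac1{1-m}}\,u(Tt,\bar x+Rx).
\end{equation}
This proves \eqref{rate}. By a covering argument, for each compact $\cK\subset\Omega$ there
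are $C$ and $\bar s$ such that, for $s\ge\bar s$,
\begin{equation}\label{K}
\begin{gathered}
\sup_{\cK}w(s)\le C\ee^{\gamma\mu s},\qquad
\int_{\bar s}^\infty\!\!\int_{\cK}\ee^{-\gamma\kappa s'}w^{-\theta}|M|^2\rd x\rd s'\le C,\\
\int_s^{s+1}\!\!\int_{\cK}\ee^{-\gamma\kappa s'}\big(w^\nu|\nabla w|^2+w^q\big)\rd x\rd s'\le C .
\end{gathered}
\end{equation}
We have $|L|\le C(w^\nu|\nabla w|^2+w^q)$. So along a sequence of integers $i\to\infty$ the
measures $\big(\int_i^{i+1}\ee^{-\gamma\kappa s}L\rd s\big)\rd x$ converge weakly-$*$ to a
locally finite signed measure $\mathfrak m$ on $\Omega$.

\medskip
\noindent$\bullet$ \textsc{Step 1. Blow-up limits.}
Let $s_n\to\infty$ and $\bar x_n\to x_*\in\Omega$. Put $\ell_n=\ee^{-\gamma s_n}$ and
\begin{equation}\label{wn}
w_n(s,x)=\ell_n^\mu\,w(s_n+s,\bar x_n+\ell_nx).
\end{equation}
These functions solve \eqref{eq.w}. By \eqref{K} they are bounded on each compact subset of
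$\RR\times\RR^d$ for large $n$. By (R1) a subsequence converges locally uniformly to some
$w_\infty\ge0$, and smoothly on $\{w_\infty>0\}$. The integral of
$\ee^{-\gamma\kappa s}w^{-\theta}|M|^2$ is invariant under \eqref{wn}, and its tails tend to
zero by \eqref{K}. So the defect of $w_\infty$ vanishes on $\{w_\infty>0\}$. By Lemma
\ref{lem.rigid}, either $w_\infty\equiv0$ or
\begin{equation}\label{limit}
w_\infty(s,x)=F_{\lambda\ee^{-\gamma s}}(x-x_0).
\end{equation}

\noindent$\bullet$ \textsc{Step 2. A nonzero limit sits on an atom of $\mathfrak m$.}
We claim that in case \eqref{limit}, along the subsequence,
\begin{equation}\label{atom}
\mathfrak m(\{x_*\})=\lambda^{-\kappa}L_*,\qquad |\bar x_n-x_*|\le R_0\,\ell_n\quad\mbox{for large }n,
\end{equation}
where $R_0$ depends only on $u$, $x_*$, $\lambda$ and $x_0$.

Fix $R>1$ and let $\chi_n(x)=\chi\big((x-\bar x_n)/(R\ell_n)\big)$. Define $\cE_n$, $\cD_n$,
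$\cI_n$ as before, with $\chi_n$ in place of $\chi$. We apply \eqref{loc1} and Lemma
\ref{lem.G} to $(R\ell_n)^\mu w(s,\bar x_n+R\ell_nx)$. This scaling multiplies $\cE_n$,
$\cD_n$ and $\cI_n$ by $(R\ell_n)^\kappa$. Hence
\[
\Big|\frac{{\rm d}\cE_n}{{\rm d}s}\Big|\le C\,\cD_n+C\,(\cD_n+\cI_n)^{1-\sigma/2}\,\cG_n^{\sigma/2},
\qquad \int_{s_n+i}^{s_n+i+1}\cG_n\le CR^{-\kappa}\ee^{-\gamma\kappa i},
\]
for $i=0,1,2,\dots$, where $\cG_n$ is $(R\ell_n)^{-\kappa}$ times the quantity $\cG$ of the
scaled solution. We use H\"older's inequality on each unit interval, together with \eqref{K}
in a fixed neighbourhood of $x_*$, and sum over $i$. The result is
\[
\limsup_{n\to\infty}\int_{s_n}^\infty\Big|\frac{{\rm d}\cE_n}{{\rm d}s}\Big|\rd s
\le CR^{-\kappa\sigma/2},
\]
with $C$ depending only on $u$ and $x_*$.

In particular $\cE_n(s)$ has a limit as $s\to\infty$, which must be
$\int\chi_n\rd\mathfrak m$. By dominated convergence,
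$\int\chi_n\rd\mathfrak m-\chi_n(x_*)\,\mathfrak m(\{x_*\})\to0$ as $n\to\infty$. At the other
end, $\cE_n(s_n)$ is the integral of $\chi(x/R)\,L(w_n,\nabla w_n)$ at $s=0$, and $w_n$
converges smoothly on compact sets. We conclude that
\begin{equation}\label{compare}
\limsup_{n\to\infty}\Big|\chi_n(x_*)\,\mathfrak m(\{x_*\})
-\int\chi\Big(\frac{x+x_0}R\Big)L(F_\lambda,\nabla F_\lambda)\rd x\Big|\le CR^{-\kappa\sigma/2}.
\end{equation}
The integral tends to $\lambda^{-\kappa}L_*>0$ as $R\to\infty$. So for some large $R=R_0$ we
have $\chi_n(x_*)\ne0$ for all large $n$, which is the second part of \eqref{atom}. For
$R\ge2R_0$ it follows that $\chi_n(x_*)=1$ for large $n$. Letting $R\to\infty$ in
\eqref{compare} gives the first part.

\medskip
\noindent$\bullet$ \textsc{Step 3. Uniqueness of the limit.}
Define
\[
\Sigma=\Big\{x_*\in\Omega:\ \limsup_{(t,x)\to(T,x_*)}\tau^{-\alpha}u(t,x)>0\Big\}.
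\]
By Steps 1 and 2, each point of $\Sigma$ is an atom of $\mathfrak m$ with positive mass. So
$\Sigma=\{x_j\}$ is at most countable. We define $\lambda_j$ by
$\mathfrak m(\{x_j\})=\lambda_j^{-\kappa}L_*$. Then
$\sum_{x_j\in\cK}\lambda_j^{-\kappa}\le|\mathfrak m|(\cK)/L_*<\infty$.

Fix $j$ and consider the limits of \eqref{wn} with $\bar x_n\equiv x_j$. At least one of them
is nonzero, by the definition of $\Sigma$ and the second part of \eqref{atom}. Each nonzero
limit has the form \eqref{limit} with $\lambda=\lambda_j$.

We show that $x_0=0$. Recentring at $\bar x_n=x_j+\ell_nx_0$ produces a limit centred at the
origin. So \eqref{atom} gives $|x_0|\le R_0$, with the same $R_0$ for all these limits. But
replacing $s_n$ by $s_n+s'$ changes $x_0$ into $\ee^{\gamma s'}x_0$. Since $\gamma>0$ and $s'$
is arbitrary, $x_0=0$.

The only possible limits are therefore $0$ and $F_{\lambda_j\ee^{-\gamma s}}$. The set of limit
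values of the continuous function $s\mapsto\ee^{-\gamma\mu s}w(s,x_j)$ is connected, so the
zero limit does not occur. In the original variables,
\begin{equation}\label{inner}
\lim_{t\nearrow T}\ \tau^{-\alpha}\sup_{|x-x_j|\le R\tau^\beta}
\big|u(t,x)-U_{\lambda_j}(t,x-x_j)\big|=0\qquad\forall\,R>0 .
\end{equation}

\noindent$\bullet$ \textsc{Step 4. The expansion.}
We have $\tau^{-\alpha}U_{\lambda_j}\le C\lambda_j^{-2/(1-m)}$. This is summable over
$x_j\in\cK$, because $2/(1-m)>\kappa$. By compactness it is enough to prove \eqref{expansion}
along sequences $t_n\nearrow T$, $\bar x_n\to x_*\in\cK$. Put $\tau_n=T-t_n$.

By dominated convergence, the terms with $x_j\ne x_*$ contribute $o(\tau_n^\alpha)$ in total.
If $x_*\notin\Sigma$, then $u(t_n,\bar x_n)=o(\tau_n^\alpha)$ by definition. Let now $x_*=x_j$.
If $|\bar x_n-x_j|/\tau_n^\beta$ stays bounded, we use \eqref{inner}. If it tends to infinity,
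then $U_{\lambda_j}(t_n,\bar x_n-x_j)=o(\tau_n^\alpha)$. The same holds for $u(t_n,\bar x_n)$,
because \eqref{atom} excludes a nonzero blow-up limit. Every sequence has a subsequence of one
of these types, and the proof is complete. \qed

\subsection{Proofs of the corollaries}

\noindent{\bf Proof of Corollary \ref{cor.ss}.}
Since $\alpha'>0$, the function $u$ is a vanishing solution. Estimate \eqref{rate} at $x=0$
gives $\alpha'\ge\alpha$. If $\alpha'=\alpha$, then $\beta'=\beta$ and $0\in\Sigma$. The
quantity under the limit in \eqref{inner} is then independent of $t$, so it is zero for every
$R$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor.L1}.}
Put $\mathcal M=\int_{B_1}u(0)\rd x$ and $\mathcal S(r)=\sup_{B_r}u(0)$, and let
$1/2\le r<R\le1$. We continue $u$ for $t>0$ by solving the homogeneous Dirichlet problem in
$B_R$. By (R1) and (R3) we obtain a vanishing solution in $B_R$, bounded by $1$, on a time
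interval $(-1,T_R)$ with
\[
T_R\le C\big(\mathcal M\,\mathcal S(R)^{p_c-1}\big)^{2/d}\le C .
\]
We normalize as in \eqref{normalize} in balls of radius $R-r$. The normalized solutions are
still bounded by $1$, so Proposition \ref{prop.bounds} gives
\[
\mathcal S(r)\le C(R-r)^{-\frac2{1-m}}\,T_R^\alpha
\le C(R-r)^{-\frac2{1-m}}\,\mathcal M^{\frac{2\alpha}d}\,
\mathcal S(R)^{1-\frac{2(\alpha+d\beta)}d}.
\]
The last exponent lies in $(0,1)$. By Young's inequality,
\[
\mathcal S(r)\le\tfrac12\,\mathcal S(R)+C(R-r)^{-C}\mathcal M^{\frac{\alpha}{\alpha+d\beta}} .
\]
The usual iteration over radii proves the estimate. For a King solution near its extinction
time the supremum is of order $\tau^\alpha$ and the mass is of order $\tau^{\alpha+d\beta}$,
so the exponent is optimal. \qed

\section*{Appendix. The phase plane. Proof of Lemma \ref{lem.profile}}

With $X=r^2F^{p-1}$, equation \eqref{eq.F} becomes the autonomous system
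\[
\dot f=XS-f(d-2-f),\qquad \dot X=(p-1)X(\mu-f),\qquad S=1-\gamma p(\mu-f).
\]
For small $(\ve,\gamma)$ the points $(0,0)$ and $(d-2,0)$ are saddles. At $\ve=\gamma=0$ they
are joined by the orbit $X=\frac d{d-2}f(d-2-f)$, on which $\dot f=\theta f(d-2-f)$.

\medskip
\noindent$\bullet$ \textsc{Persistence of the connection.}
Let $f_0=(d-2)/2$. For small $(\ve,\gamma)$, the unstable manifold of the first saddle is a
graph $X_-(f)$ over $[0,f_0]$, and the stable manifold of the second one is a graph $X_+(f)$
over $[f_0,d-2]$. Both are smooth in $(f,\ve,\gamma)$. We differentiate
${\rm d}X/{\rm d}f=\dot X/\dot f$ with respect to $\gamma$ at $\ve=\gamma=0$, where $\mu=f_0$.
The functions $G_\pm=\partial_\gamma X_\pm$ solve
\[
\frac{{\rm d}G_\pm}{{\rm d}f}=A(f)\,G_\pm+\frac{p(p-1)X^2(\mu-f)^2}{\dot f^2},\qquad
A(f)=\frac{(p-1)(f-\mu)f(d-2-f)}{\dot f^2},
\]
with $G_-(0)=G_+(d-2)=0$. The integrating factor $\exp(-\int_{f_0}^fA)$ is at most $1$, and
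the source is positive for $f\ne f_0$. Hence $G_-(f_0)>0>G_+(f_0)$.

The implicit function theorem gives a smooth $\gamma(\ve)$, with $\gamma(0)=0$, for which the
two graphs meet. The connecting orbit is
\[
X=f(d-2-f)\,\Xi(f,\ve),\qquad \Xi\in C^\infty\big([0,d-2]\times[0,\ve_0]\big),\qquad
\Xi(f,0)=\frac d{d-2}.
\]
On it $\dot f=f(d-2-f)(\Xi S-1)$, with $\Xi S-1=\theta+O(\ve)$. So $f$ increases from $0$ to
$d-2$, and it approaches both values at a power rate in $r$. After fixing the scale by
$F(0)=1$, we get a positive decreasing solution of \eqref{eq.F} such that $r^{d-2}F$ has a
positive limit. By the uniqueness result of \cite{PZ}, it is King's profile.

\medskip
\noindent$\bullet$ \textsc{Regularity.}
We have
\[
\frac1h=\frac Xf=(d-2-f)\,\Xi,\qquad \frac h{1+z}=\frac1{f+(d-2-f)\,\Xi},\qquad
\frac z{1+z}=\frac f{f+(d-2-f)\,\Xi}.
\]
At $\ve=0$ the last expression is $f/(d-\theta f)$. So for small $\ve$ it is a diffeomorphism
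of $[0,d-2]$ onto $[0,1]$, and ``regular'' means smooth in $(f,\ve)$. This covers $f$, $S$,
$h/(1+z)$ and $N/h=2S/h-2(d-1)+(p+1)f$. Their values at $\ve=0$ follow by substitution. Next,
\[
\frac{\dot h}h=\frac Sh-d+pf,\qquad
\frac{\dot\Gamma}\Gamma=-\gamma pX+\nu f-\frac{\dot h}{h}
=d-\frac{d}{d-2}\,f-\frac Sh-\gamma pX .
\]
Since $\dot h=0$ at $f=0$, we get $S=dh$ there. The last expression is smooth in $(f,\ve)$. It
vanishes at $f=0$ and at $f=d-2$, where $\dot f$ has simple zeros, and it vanishes identically
when $\ve=0$. Hence ${\rm d}\log\Gamma/{\rm d}f$ is smooth, and $\Gamma$ is regular. At $\ve=0$
it is constant, equal to its value $2\theta$ at the origin.

\medskip
\noindent$\bullet$ \textsc{The sign of $\gamma$.}
Pohozaev's identity $\int\Delta F\,(x\cdot\nabla F+f_0F)\rd x=0$ gives
\[
\Big(f_0-\frac d{p+1}\Big)\int F^{p+1}\rd x=\gamma p\int F^{p+1}(\mu-f)(f_0-f)\rd x .
\]
The left-hand side is positive for $\ve>0$. The last integral is positive at $\ve=0$, hence for
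small $\ve$ by dominated convergence. So $\gamma>0$. \qed

\section{Concluding remarks and open problems}\label{s.cr}

\noindent{\bf\ref{s.cr}.1.} The computation leading to \eqref{identity} uses only the profile
equation, the monotonicity of $z$ and a solution of \eqref{ode}. Closeness to $m_s$ enters in
Lemmas \ref{lem.profile} and \ref{lem.l}, in the positivity of $Q$, and in \eqref{pointwise}.
These are all statements about functions of one variable. This is why $m_0$ does not depend on
the solution or on the domain.

\medskip
\noindent{\bf\ref{s.cr}.2.} The following questions are not answered here.

$\bullet$ Does Theorem \ref{thm.main} hold for all $0<m<m_s$? We do not expect the form
\eqref{defQ} to remain positive for small $m$, so another functional is probably needed.

$\bullet$ For the radial data of \cite{GP} one has $\Sigma=\{0\}$. Is $\Sigma$ a single point
for generic data of the Cauchy or the Dirichlet problem?

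$\bullet$ The focusing solutions of the porous medium equation are also self-similar of the
second kind, and the algebra of Section \ref{s.ent} has a formal counterpart for them. For
which $m>1$ and $d$ does it produce a positive dissipation?

\end{document}
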